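\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[lemma]
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{alg}{Algorithm}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\BfPara}[1]{\smallskip\noindent\textbf{#1.}}

\title{Scheduling with Duplication on Unboundedly Many Machines:\\ The Approximation Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study makespan minimization in the model of Papadimitriou and Yannakakis. A directed acyclic graph of jobs is executed on unboundedly many identical machines, a result takes time to reach other machines, and jobs may be duplicated. Their 2-approximation from 1988 has remained the best known, even for unit jobs and a uniform delay.

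For a uniform delay and arbitrary processing times, we give a deterministic polynomial time $(1+\Omega+\eps)$-approximation for every fixed $\eps>0$. Here $\Omega=0.5671\ldots$ is the solution of $\Omega e^{\Omega}=1$. The algorithm rounds a time-indexed version of the duplication linear program of Rajaraman, Stalfa, and Yang.

We then show that $1+\Omega$ is the best possible constant under the Small-Set Expansion Hypothesis, even for unit jobs. Under the same hypothesis, the factor 2 is best possible when the delay depends on the job whose result is sent.
\end{abstract}

\section{Introduction}

In a parallel computation, a processor that needs an intermediate result can either wait for it or compute it again. When latency is large compared with the cost of an operation, recomputation is often faster, and parallel programs for stencils and similar workloads use it routinely. A scheduler must then decide which jobs to repeat on each machine, and in what order, so that local work overlaps with communication.

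Papadimitriou and Yannakakis~\cite{PY90} isolated this decision by making the number of machines unbounded. They proposed the optimal makespan, as a function of the delay, as an architecture-independent measure of the running time of a parallel algorithm. They proved that it is NP-hard to compute and gave a 2-approximation. Better guarantees were later found for small delays. To our knowledge, the factor 2 has not been improved in general and an approximation scheme has not been ruled out; see the accounts in~\cite{DKR20,DKR22}.

This paper improves the factor 2 and, under a standard complexity hypothesis, determines the best possible ratio.

\subsection{Overview of our results}

\begin{definition}[Scheduling with Duplication]\label{def:model}
The input is a DAG on a set $V$ of $n$ jobs. Job $u$ has a rational length $p_u>0$ and a rational delay $c_u\ge0$. A schedule runs one or more copies of every job, without preemption, on any number of identical machines, each of which runs one job at a time. Job $u$ \emph{arrives} $c_u$ time units after its first copy completes. It is \emph{available} on a machine once it has arrived or has been completed on that machine. A copy of $v$ may start only when every $u$ with an arc $u\to v$ is available on its machine. The goal is to minimize the makespan, and $\opt$ denotes the minimum. The delay is \emph{uniform} if all $c_u$ equal one value $c$.
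\end{definition}

Throughout, $\Omega=0.5671\ldots$ is the number satisfying $\ln(1/\Omega)=\Omega$.

\BfPara{Uniform delay (Section~\ref{sec:alg})}
Our main result is unconditional.

\begin{theorem}\label{thm:alg}
For every fixed $\eps>0$, scheduling with duplication under a uniform delay has a deterministic polynomial time $(1+\Omega+\eps)$-approximation algorithm.
\end{theorem}

\BfPara{A matching lower bound (Section~\ref{sec:hard})}
Our lower bounds assume the Small-Set Expansion Hypothesis (SSEH) of Raghavendra and Steurer~\cite{RS10}, which is stated in Section~\ref{sec:sse}.

\begin{theorem}\label{thm:hard}
Under SSEH, scheduling with duplication under a uniform delay is NP-hard to approximate within any constant less than $1+\Omega$, even for unit jobs.
\end{theorem}

\BfPara{Job delays (Section~\ref{sec:job})}
The 2-approximation of~\cite{PY90} also applies when the delays $c_u$ differ. In that generality it is optimal.

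\begin{theorem}\label{thm:job}
Under SSEH, scheduling with duplication under job delays is NP-hard to approximate within any constant less than $2$, even for unit jobs.
\end{theorem}

\subsection{Overview of our techniques}

\BfPara{The linear program (Section~\ref{sec:lp})}
Our starting point is the framework with which Rajaraman, Stalfa, and Yang~\cite{RSY23}, building on Maiti et al.~\cite{MRS20}, obtain polylogarithmic approximations on a bounded set of heterogeneous machines. Their linear program gives each job a fractional local schedule of the predecessors duplicated beside it, subject to the capacity of one machine. A threshold selects the duplicates, and time is stretched so that the remaining predecessors arrive when needed.

We use the same plan with three changes. The duplication variables are indexed by time, over a window several delays long. We try every threshold. Finally, the arrival times in the program come from a schedule that we maintain and repeatedly improve.

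\BfPara{The rounded solution as a queue (Sections~\ref{sec:round}--\ref{sec:queue})}
Take the delay to be 1 and stretch time by a factor $\rho$. A random threshold turns the local schedule into a queue with expected load at most $1/\rho$. For each time step we also guess the available job that our current schedule completes last. Unless the schedule can be improved, this guess confines the backlogs of all thresholds to a common interval of length 1. It follows that the expected backlog is essentially at most $1/\rho$, and then that the smallest backlog is essentially at most $e^{1-\rho}$. The stretch leaves slack $\rho-1$, and these two quantities meet at $\rho=1+\Omega$.

\BfPara{Hardness (Sections~\ref{sec:hard}--\ref{sec:sse})}
The worst case of the queue can be realized on a layered graph that splits into many thin, ordered columns. If instead any two large sets in consecutive layers are joined by an arc, a machine must process the layers almost one at a time. Bazzi and Norouzi-Fard~\cite{BN15} hypothesized that these two kinds of graph are hard to distinguish, and we derive this from SSEH. The reduction uses tuples of vertices, as in~\cite{RS10}. Its analysis steers a conditional probability one coordinate at a time, an idea taken from tampering attacks on product distributions~\cite{MDM18,MM19}.

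\subsection{Related work}

\BfPara{Duplication on unboundedly many machines}
Jung, Kirousis, and Spirakis~\cite{JKS93} solve the problem exactly in time $O(n^{c+1})$ for unit jobs and integer delay $c$. Colin and Chr\'etienne~\cite{CC91} solve it when delays are at most job lengths. Palis, Liou, and Wei~\cite{PLW96} obtain a ratio that depends on the granularity of the DAG and tends to 2 as delays grow.

\BfPara{Other models with communication delays}
For a bounded number of machines with duplication, Lep\`ere and Rapine~\cite{LR02} give an asymptotic $O(\log c/\log\log c)$-approximation. Related machines are treated in~\cite{MRS20} and non-uniform delays in~\cite{RSY23}. Without duplication, Davies et al.~\cite{DKR20} give a polylogarithmic approximation for a uniform delay, and superconstant hardness is known for non-uniform delays~\cite{DKR22,GRT26}. None of these results improves the factor 2 in our model.

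\BfPara{Hardness of layered graphs}
Bansal and Khot~\cite{BK09} proved the two-layer case of the hypothesis of~\cite{BN15} from a variant of the Unique Games Conjecture, and Svensson~\cite{Sve11} applied it to makespan scheduling. Manurangsi~\cite{Man17} obtained a two-layer gap of this kind from SSEH. Our reductions need many layers and an ordering with no exceptional vertices.

\subsection{Discussion and open problems}

The lower bounds are conditional. They use SSEH only through Lemma~\ref{lem:layered}, so an unconditional proof of that lemma would make both unconditional. The exponent in our running time is $O(\eps^{-1}\log(1/\eps))$, and it would be useful to avoid the guessing that causes it. Theorem~\ref{thm:job} relies on delays being charged along arcs. We do not know the threshold when job delays are charged between all comparable pairs, as they are in~\cite{RSY23}.

\section{Scheduling under a Uniform Delay}\label{sec:alg}

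In this section we prove Theorem~\ref{thm:alg}. An \emph{ideal} is a set of jobs that contains all ancestors of its members. Under a uniform delay, the jobs available on a machine at a given time form an ideal. Indeed, the in-neighbors of a job run on that machine were available when it started, and the in-neighbors of a job that has arrived have also arrived. We write $x^+=\max\{x,0\}$.

\subsection{Parameters and normalization}

Let $q=\max\{300,\lceil13/\eps\rceil\}$ and $\delta=1/q$. Fix a rational $\rho$ with $1+\Omega+8\delta\le\rho\le1+\Omega+9\delta$. Then $1.5<\rho<1.6$, and so $\rho-1\le1/\rho$. Put
\[
\sigma=\rho\delta,\qquad H=q+\lceil4q\ln(2q)\rceil,\qquad b_j=\rho(j\delta-1)+1 .
\]
By Lemma~\ref{lem:unit}, at the cost of a factor $1+2\delta$ we may assume that $c=1$, that all jobs have the same length $p$, and that $\delta$ is an integer multiple of $p$.

The algorithm maintains a feasible schedule, and $a(u)$ denotes the first completion time of $u$ in it. Initially each job has its own machine, which runs that job and all its ancestors without idling.

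\subsection{The linear program}\label{sec:lp}

A \emph{guess} consists of an integer $N\in[1,n]$ and a \emph{witness} $w_j\in V\cup\{\bot\}$ for each $j_0\le j\le N$, where $j_0=\max\{0,N-H\}$. If $j_0=0$ we require $w_0=\bot$. Let $m_j=a(w_j)$, with $a(\bot)=0$. The program for this guess has variables $z_{u,j}\in[0,1]$ for $u\in V$ and $j_0\le j\le N$.
\begin{align}
&z_{u,j}\ge z_{u',j} &&\forall j,\ \forall\,u\to u' \label{lp:ideal}\\
&z_{u,j}\ge z_{u,j-1} &&\forall u,\ \forall j>j_0 \label{lp:time}\\
&z_{w_j,j}=1 &&\forall j:\ w_j\ne\bot \label{lp:in}\\
&z_{u,j}=0 &&\forall u,j:\ a(u)>m_j \label{lp:out}\\
&p\sum_{u:\ a(u)+1>b_j}(z_{u,j}-z_{u,j-1})\le\delta &&\forall j>j_0 \label{lp:load}
\end{align}

\BfPara{Variables} The program describes a single machine, and $z_{u,j}$ indicates that $u$ is available there at time $j\delta$.

\BfPara{Witnesses (\ref{lp:in}, \ref{lp:out})} Among the jobs available at step $j$, the witness has the largest value of $a$.

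\BfPara{Duplicates (\ref{lp:load})} A newly available job is charged to the machine unless our schedule delivers it by time $b_j$.

\smallskip
Fix an optimal schedule, and let $t(u)$ be the first completion time of $u$ in it.

\begin{lemma}\label{lem:valid}
If $a(v)>\rho\,t(v)$ for some job $v$, then some guess has a feasible program and satisfies
\[
N\ge q,\qquad m_{j_0}\le\rho j_0\delta,\qquad m_N>\rho(N-1)\delta .
\]
\end{lemma}
\begin{proof}
Choose $v$ so that every ancestor $u$ of $v$ has $a(u)\le\rho\,t(u)$. We have $t(v)>1$. Otherwise nothing arrives before $v$ starts, so all its ancestors run on its machine, and $t(v)$ is at least the initial value of $a(v)$. Hence $N=\lceil t(v)/\delta\rceil$ is at least $q$. Also $N\le n$, since $t(v)\le np$.

\BfPara{LP solution} Consider a machine that completes $v$ at time $t(v)$ in the optimal schedule. Among $v$ and its ancestors, let $I_j^*$ be the jobs available there at time $j\delta$. Let $z_{\cdot,j}$ be the indicator of $I_j^*$. Let $w_j$ maximize $a$ over $I_j^*$, with $w_j=\bot$ if this set is empty.

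\BfPara{Feasibility} The sets $I_j^*$ are nested ideals, so (\ref{lp:ideal})--(\ref{lp:out}) hold. Suppose $u\in I_j^*$ has arrived by time $j\delta$ in the optimal schedule. Then $u\ne v$, because $t(v)+1>N\delta$. Therefore $a(u)+1\le\rho\,t(u)+1\le b_j$. Every job that contributes to (\ref{lp:load}) thus completes on the machine during $((j-1)\delta,j\delta]$, and there are at most $\delta/p$ such jobs.

Since $j_0\delta<t(v)$, the set $I_{j_0}^*$ contains only ancestors $u$ of $v$, each with $t(u)\le j_0\delta$. This bounds $m_{j_0}$. Finally, $v\in I_N^*$ gives $m_N\ge a(v)>\rho(N-1)\delta$.
\end{proof}

\subsection{Rounding the solution and improving the schedule}\label{sec:round}

Given a feasible $z$ and a threshold $\theta\in(0,1]$, define
\[
I_j=\{u:z_{u,j}\ge\theta\},\qquad D_j=\{u\in I_j\setminus I_{j-1}:a(u)+1>b_j\},\qquad \ell_j=p|D_j| .
\]
The sets $I_j$ are nested ideals. If $\theta$ is uniformly random, (\ref{lp:load}) gives $\E\ell_j\le\delta$.

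For $j_0\le k\le N$, \emph{trial $k$} is a new machine that runs $D_{k+1},\dots,D_N$ in this order, each set in topological order. It starts each job as early as possible, given that every job $u$ arrives at time $a(u)+1$. Adding a trial to the schedule preserves feasibility. A trial is \emph{improving} if it completes some job $u$ before time $a(u)$.

\begin{alg}\label{alg:main}
For every guess with a feasible program, compute a solution $z$ and form all trials for all thresholds. If some trial is improving, add it to the schedule, update $a$, and begin again. Otherwise, delete all copies that complete after $\max_u a(u)$ and return the schedule.
\end{alg}

There are $n^{O(H)}$ guesses, and each solution has $O(nH)$ distinct roundings. Every $a(u)$ is a multiple of $p$ and is at most $np$, so there are at most $n^2$ improvements. The algorithm therefore runs in polynomial time.

\begin{lemma}\label{lem:backlog}
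Consider any solution $z$ computed in the last pass of Algorithm~\ref{alg:main}. For each $\theta$ there are numbers $Q_{j_0},\dots,Q_N$ such that
\[
Q_j\le(Q_{j-1}-\sigma)^++\ell_j\quad(j>j_0),\qquad (m_j-b_j)^+\le Q_j\le(m_j+1-b_j)^+\quad(j\ge j_0).
\]
Moreover, if $j_0=0$ then $Q_0=\rho-1$.
\end{lemma}
\begin{proof}
Let $f_{j_0}=0$ if $j_0=0$, and $f_{j_0}=m_{j_0}+1$ otherwise. For $j>j_0$ let
\[
f_j=\min\bigl\{m_j+1,\ \max\{f_{j-1},b_j\}+\ell_j\bigr\}.
\]
We show by induction that, by time $f_j$, some trial $k\le j$ has finished $D_{k+1},\dots,D_j$ and has all of $I_j$ available. By (\ref{lp:out}), all of $I_j$ arrives by time $m_j+1$, and $I_0$ is empty when $j_0=0$. So $k=j$ handles the base case and the first term of the minimum. For the second term, take the trial for $j-1$. At time $\max\{f_{j-1},b_j\}$ it has all of $I_j\setminus D_j$ available. Since $I_j$ is an ideal, it finishes $D_j$ within a further $\ell_j$ time units.

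If $w_j\ne\bot$, then $w_j\in I_j$ by (\ref{lp:in}), so $w_j$ is available on a trial at time $f_j$. No trial is improving, and hence $f_j\ge m_j$. If $w_j=\bot$ this inequality is trivial. Now set $Q_j=(f_j-b_j)^+$, and use $b_j-b_{j-1}=\sigma$ and $b_0=1-\rho$.
\end{proof}

\subsection{Bounding the makespan}\label{sec:queue}

\begin{lemma}\label{lem:queue}
Let $Q_{j_0},\dots,Q_N$ and $\ell_{j_0+1},\dots,\ell_N$ be nonnegative random variables with $\E\ell_j\le\delta$ and $Q_j\le(Q_{j-1}-\sigma)^++\ell_j$. Suppose each $Q_j$ takes its values in some fixed interval of length $1$. Suppose also that one of the following holds:
\begin{enumerate}
\item[(a)] $N-j_0=H$ and $Q_{j_0}\le2$;
\item[(b)] $N-j_0\ge q$ and $Q_{j_0}\le1/\rho$.
\end{enumerate}
Then $Q_N<\Omega$ with positive probability.
\end{lemma}
\begin{proof}
We first bound the mean.

\begin{claim}\label{clm:mean}
$\E Q_j\le1/\rho+2\delta$ for $N-q\le j\le N$.
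\end{claim}
\begin{proof}
If $Q_j\ge\sigma$ always, then $\E\min\{Q_j,\sigma\}=\sigma$. Otherwise $Q_j\le1+\sigma$ always, and then $\min\{Q_j,\sigma\}\ge\sigma Q_j/(1+\sigma)$. Since $(x-\sigma)^+=x-\min\{x,\sigma\}$, both cases give
\[
\E Q_{j+1}\le g(\E Q_j),\qquad\text{where } g(x)=x+\delta-\sigma\min\Bigl\{1,\frac{x}{1+\sigma}\Bigr\}.
\]
The function $g$ is nondecreasing and convex, and it fixes $x^*=1/\rho+\delta$. This settles case (b). For case (a), note that $g(2)=2+\delta-\sigma\le2-\delta/2$. By convexity, $g(x)-x^*\le(1-\delta/4)(x-x^*)$ on $[x^*,2]$. After $4q\ln(2q)$ or more steps, the mean thus exceeds $x^*$ by at most $2e^{-\ln(2q)}=\delta$.
\end{proof}

Let $k=\lceil(1-\Omega)/\sigma\rceil\le q$. For $0\le i\le k$ put
\[
\lambda_i=\Omega+i\sigma,\qquad \phi_i=\E\min\{Q_{N-i}/\lambda_i,\,1\}.
\]
For all $x\ge0$ and $\lambda>0$ we have $\min\{(x-\sigma)^+/\lambda,1\}\le\min\{x/(\lambda+\sigma),1\}$. The recurrence therefore gives $\phi_i\le\phi_{i+1}+\delta/\lambda_i$.

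Suppose $Q_N\ge\Omega$ almost surely, so that $\phi_0=1$. Since $\lambda_{k-1}<1\le\lambda_k$, Claim~\ref{clm:mean} yields
\[
1\le\E Q_{N-k}+\sum_{i=0}^{k-1}\frac{\delta}{\lambda_i}
\le\frac1\rho+2\delta+\frac\delta\Omega+\frac1\rho\int_\Omega^1\frac{dx}{x}
\le\frac{1+\Omega}{\rho}+4\delta .
\]
Thus $\rho\le1+\Omega+4\rho\delta<1+\Omega+8\delta$, contrary to the choice of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Suppose Algorithm~\ref{alg:main} stops with $a(v)>\rho\,t(v)$ for some $v$. Take the guess of Lemma~\ref{lem:valid}, and apply Lemma~\ref{lem:backlog} with a uniformly random $\theta$. If $j_0=0$, then $N\ge q$ and $Q_0=\rho-1\le1/\rho$. Otherwise $N-j_0=H$ and $Q_{j_0}\le\rho j_0\delta+1-b_{j_0}=\rho$. In both cases Lemma~\ref{lem:queue} applies. But for every $\theta$,
\[
Q_N\ge m_N-b_N>\rho-1-\sigma>\Omega,
\]
a contradiction. So the makespan is at most $\rho\cdot\opt$. Including the normalization, the ratio is $\rho(1+2\delta)\le1+\Omega+13\delta\le1+\Omega+\eps$.
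\end{proof}

\section{Hardness under a Uniform Delay}\label{sec:hard}

In Sections~\ref{sec:hard}--\ref{sec:sse}, $n$ denotes the size of a layer and $0<\eps<1/3$.

\begin{definition}
An \emph{$(N,\eps)$-layered graph} has layers $\Lambda_1,\dots,\Lambda_N$ of $n$ vertices each, and every arc goes from a layer to the next. Each vertex, together with its ancestors, forms a set of size at most $\eps n$.
\begin{itemize}
\item The graph is \emph{ordered} if its vertices have integer labels that never decrease along an arc, and there are widths $w_a\in[0,\eps]$ with $\sum_aw_a\le1+\eps$ such that each layer has at most $w_an$ vertices of label $a$.
\item The graph is \emph{mixing} if any two sets of at least $\eps n$ vertices in consecutive layers are joined by an arc.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:layered}
Under SSEH, for all $N$ and $\eps$, it is NP-hard to distinguish ordered $(N,\eps)$-layered graphs from mixing ones.
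\end{lemma}

The proof is in Section~\ref{sec:sse}. In both scheduling reductions, every job has length $1/n$ and every delay is an integer. Multiplying all times by $n$ gives unit jobs and integer delays. Let $\beta=1-3\eps$.

\begin{lemma}\label{lem:serial}
Suppose the DAG contains a mixing layered graph, and fix a schedule and a machine. Let $G_k$ be the first time at which more than $(1-\eps)n$ jobs of $\Lambda_k$ are available on that machine, and let $G_0$ be the earliest start of a job of $\Lambda_1$ on any machine. Let $r_k$ be the earliest arrival of a job of $\Lambda_k$. Then $G_k\ge\min\{r_k,G_{k-1}+\beta\}$.
\end{lemma}
\begin{proof}
Suppose $G_k<r_k$. Then the jobs of $\Lambda_k$ available at time $G_k$ were all run on the machine. Let $g$ be the time at which it has first completed $\lceil\eps n\rceil$ distinct jobs of $\Lambda_k$. Their in-neighbors are available at time $g$. For $k\ge2$, mixing implies that fewer than $\eps n$ jobs of $\Lambda_{k-1}$ are unavailable at that time, so $g\ge G_{k-1}$. This also holds for $k=1$. Between $g$ and $G_k$ the machine runs at least $(1-\eps)n-\lceil\eps n\rceil$ jobs, which is at least $\beta n$ because $\eps n\ge1$.
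\end{proof}

\BfPara{The instance}
Fix $\rho\in(1,1+\Omega)$, so that $e^{1-\rho}>\rho-1$. Choose an integer $q$ so large that, for all sufficiently small $\eps$,
\begin{equation}\label{eq:choice}
q\exp\Bigl(-\frac{\rho-1+2\rho\eps}{1-\rho\eps}\Bigr)\ge(\rho-1)q+2 .
\end{equation}
Given an $(N,\eps)$-layered graph, add all arcs from $\Lambda_i$ to $\Lambda_j$ whenever $j\ge i+q$. Set the delay to $q$.

\begin{lemma}\label{lem:no}
If the layered graph is mixing, then $\opt\ge\beta(N-q)$.
\end{lemma}
\begin{proof}
We show by induction that $G_k\ge\beta k$ on every machine. No job of $\Lambda_k$ starts before time $\beta(k-q)$. This is trivial for $k\le q$, and otherwise it holds because such a job needs all of $\Lambda_{k-q}$. Hence $r_k\ge\beta(k-q)+q\ge\beta k$, and Lemma~\ref{lem:serial} completes the induction. The bound on start times for $k=N$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:yes}
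If the layered graph is ordered, then $\opt\le N/\rho+q$.
\end{lemma}
\begin{proof}
Let $B(x)=x/\rho+2q$. By induction on $j$, we give each $v\in\Lambda_j$ a machine that completes it by time $B(j)-q$, so that it arrives by time $B(j)$. If $j\le q$, we run $v$ and its ancestors in time at most $\eps$. Now let $j=k+q$ with $k\ge1$.

Take the longest initial segment of the labels whose total width is at most $1/\rho$, and call these labels \emph{low}. The other labels have total width at most $1-1/\rho+2\eps$. The machine of $v$ works in three phases.

\emph{Phase 1.} For $i=1,\dots,k$, it runs the jobs of $\Lambda_i$ with low labels during $[B(i-q),B(i-q+1)]$, an interval of length $1/\rho$. Their in-neighbors in the layered graph have low labels and have just been run. Their other in-neighbors have arrived by time $B(i-q)$.

\emph{Phase 2.} Write the current time as $B(k+1-Y)$, so that initially $Y=q$. The machine handles the remaining labels in increasing order. For label $a$, it runs the jobs of that label in the layers $i$ with $k+1-Y<i\le k$, layer by layer. The earlier layers have arrived, as have all layers up to $k-q$, and smaller labels are available in all layers up to $k$. So this step is feasible, and it makes label $a$ available in all layers up to $k$. It involves at most $Y$ layers. We allot it exactly $Yw_a$ time, which replaces $Y$ by $Y(1-\rho w_a)$.

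By $1-x\ge e^{-x/(1-x)}$ and (\ref{eq:choice}), the final value of $Y$ is at least $(\rho-1)q+2$.

\emph{Phase 3.} All layers up to $k$ are now available. No added arc joins two of the layers $k+1,\dots,k+q$, so $v$ and its remaining ancestors take time at most $\eps$. Thus $v$ completes by
\[
B\bigl(k-1-(\rho-1)q\bigr)+\eps=B(k+q)-q-1/\rho+\eps\le B(j)-q.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The ratio of the bounds in Lemmas~\ref{lem:no} and~\ref{lem:yes} tends to $(1-3\eps)\rho$ as $N$ grows. Take $\rho$ close to $1+\Omega$, then $\eps$ small and $N$ large, and apply Lemma~\ref{lem:layered}.
\end{proof}

\section{Hardness under Job Delays}\label{sec:job}

Fix $\rho\in(1,2)$ and define
\[
\alpha=\frac2\rho-1,\qquad\Gamma=\Bigl\lceil\frac4\alpha\Bigr\rceil,\qquad w=\frac{\alpha}{4\Gamma},\qquad C=\Bigl\lceil\frac4w\Bigr\rceil .
\]
Let $x_0=0$ and $x_b=\Gamma^b$ for $1\le b\le C$. Let $N=2x_C$ and $\eps\le w/2$. Given an $(N,\eps)$-layered graph, number its layers backwards as $L_x=\Lambda_{N+1-x}$, and write $\bar x=\min\{x,x_C\}$.

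\BfPara{The instance}
For each $A=1,\dots,A^*$, take a copy of the layered graph and a \emph{clock} job $v_A$ of delay 0. In copy $A$, every job of $L_1$ has an arc to $v_A$. Every job of $L_x$ has delay $\bar x+1$, and it has an arc from $v_{A-2\bar x}$ if $A-2\bar x\ge1$.

\begin{lemma}\label{lem:jobno}
If the layered graph is mixing, then $\opt\ge\beta A^*$.
\end{lemma}
\begin{proof}
We show by induction that $v_A$ does not start before time $\beta A$. By the induction hypothesis, no job of $L_x$ in copy $A$ starts before $\beta(A-2\bar x)$. So none arrives before $\beta(A-2\bar x)+\bar x+1\ge\beta(A-x+1)$. In the notation of Lemma~\ref{lem:serial}, this says that $G_0\ge\beta(A-N)$ and $r_k\ge\beta(A-N+k)$. Hence $G_N\ge\beta A$ on every machine, and $v_A$ needs all of $\Lambda_N$.
\end{proof}

\begin{lemma}\label{lem:jobyes}
If the layered graph is ordered, then $\opt\le(A^*+N)/\rho$.
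\end{lemma}
\begin{proof}
Greedily merge consecutive labels into \emph{columns} of total width at most $w$. Every column but the last has width more than $w/2$, so there are at most $C$ columns. Number them $1,2,\dots$ in reverse order. The in-neighbors of a job in column $a$, other than its clock, then lie in columns $a'\ge a$.

We show by induction that $v_A$ can be completed by time $T=(A+N)/\rho$. The clock needed by $L_x$ in copy $A$, if there is one, arrives by time $T-(1+\alpha)\bar x>0$. At that time we start each job of $L_x$, with its ancestors in the copy, on a machine of its own. This takes time at most $\eps$, so all of $L_x$ arrives by
\begin{equation}\label{eq:arrival}
T-\alpha\bar x+2 .
\end{equation}

Next we form a list that begins with $v_A$ and continues with stages $b=1,\dots,C$. Stage $b$ covers the layers $x_{b-1}<x\le x_b$. It first lists their jobs in column $b$ by increasing $x$, and then their jobs in all columns greater than $b$ by increasing $x$. Thus a job of $L_x$ in column $a$ is listed exactly when $x\le x_a$. In particular, all of $L_1$ is listed. A new machine runs the list in reverse, without idling, and finishes at time $T$.

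Consider a listed job $u\in L_x$ in column $a$ and stage $b$. Since $x_b\le\Gamma x$, it starts at most $\eps+x+wx_b\le(1+\alpha)x$ time units before $T$. So its start time is positive and its clock has arrived. Any listed in-neighbor of $u$ comes later in the list and has already been run.

Suppose $u$ has an unlisted in-neighbor in $L_{x+1}$, in column $a'\ge a$. Then $x+1>x_{a'}\ge x_a\ge x$, so $x=x_a$ and $b=a$. In this case $u$ starts at most
\[
\eps+x_{a-1}+wx_a\le(\eps+1/\Gamma+w)x_a\le\alpha x_a/2
\]
time units before $T$. By (\ref{eq:arrival}), the in-neighbor arrives by $T-\alpha x_a+2\le T-\alpha x_a/2$. So the schedule is feasible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:job}]
The ratio of the bounds in Lemmas~\ref{lem:jobno} and~\ref{lem:jobyes} tends to $(1-3\eps)\rho$ as $A^*$ grows. Take $\rho$ close to 2, then $\eps$ small and $A^*$ large, and apply Lemma~\ref{lem:layered}.
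\end{proof}

\section{Reduction from Small-Set Expansion to Layered Graphs}\label{sec:sse}

In this section we prove Lemma~\ref{lem:layered}. View a regular weighted graph as a symmetric stochastic matrix $P$ on a vertex set $U$ with the uniform measure. A \emph{random edge} $(u,v)$ has $u$ uniform and $v$ drawn from $P(u,\cdot)$. Let $e(S)=\Pr[u,v\in S]$.

\BfPara{The hypothesis~\cite{RS10}}
SSEH asserts that for every $\eta>0$ there is $\delta\in(0,1/2]$ for which the following cases are NP-hard to distinguish, on graphs where $\delta|U|$ is an integer.
\begin{itemize}
\item \textsc{Yes}: some set $S$ of measure $\delta$ has $e(S)\ge(1-\eta)\delta$.
\item \textsc{No}: every set $S$ of measure $\delta$ has $e(S)\le\eta\delta$.
\end{itemize}
We may assume that $|U|$ exceeds any given constant. We may assume $\delta\le2\eta$, since a random set of measure $\delta$ has $\E e(S)\ge\delta^2/2$, and the \textsc{No} case would otherwise be empty. We may also assume that $P$ is the random walk on an unweighted $|U|^2$-regular multigraph. To arrange this, round the off-diagonal entries down to multiples of $|U|^{-2}$ and move the deficit to the diagonal. This changes $e(S)$ by at most $\delta/|U|$, which is absorbed by starting from $\eta/2$.

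\BfPara{Parameters}
Choose an integer $K\ge1$ such that a binomial variable with mean at least $K$ and success probability at most $1/2$ takes no value with probability above $\eps/2$. Set
\[
L=\Bigl\lceil\frac{16}{\eps^2}\Bigr\rceil,\quad \lambda=\frac4\eps\ln\frac8\eps,\quad \gamma=\frac{\eps}{32KLN^2},\quad \tau=\frac{\gamma}{4\lambda},\quad D=1+\Bigl\lceil\frac2\tau\Bigr\rceil,\quad M=\frac4{\gamma\tau^2}.
\]
Then choose $\eta\le\gamma/2$ so small that
\begin{equation}\label{eq:eta}
4KD^N\eta\le\frac{\eps}{4N},\qquad 40KD^2M^2\eta^{1/3}\le\frac\eps8 .
\end{equation}
Let $\delta$ be given by SSEH. Put $R=\lceil K/\delta\rceil$, $r=\lceil\gamma R\rceil$, and $R_j=R+2Lr(j-1)$. Then $R\delta\le2K$, $r\le2\gamma R$, and $R_j\le2R$ for $j\le N$.

\BfPara{The layered graph}
Let $\mathcal T_1=U$, viewing each vertex as a one-node rooted tree. A tree $y\in\mathcal T_{j+1}$ consists of a root in $U$, a sequence of $D$ edges leaving the root (repetitions allowed), and trees $y^1,\dots,y^D\in\mathcal T_j$ rooted at the other ends of these edges. We call the $y^k$ the \emph{branches} of $y$. In a uniformly random tree, each branch is uniform on $\mathcal T_j$, and the branches are independent given the root. Each tree that we use has fewer than $D^N$ edges, and each of them is distributed as a random edge.

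Layer $j$ consists of the tuples in $\mathcal T_j^{R_j}$. There is an arc from $X$ in layer $j$ to $Y$ in layer $j+1$ if, for some injection $\pi$, each $X_i$ is a branch of $Y_{\pi(i)}$. To equalize the layers, let $n$ be the product of their sizes. Replicate the tuples of each layer equally often so that the layer has $n$ vertices, with copies inheriting arcs.

The construction has polynomial size. Each tuple has a constant number of ancestor tuples, and each tuple has at most $n/|U|$ copies. So the graph is $(N,\eps)$-layered once $|U|$ is large. Replication preserves the properties of being ordered and mixing, with sizes measured as fractions of a layer, so we argue about uniformly random tuples.

\begin{lemma}\label{lem:complete}
In the \textsc{Yes} case, the layered graph is ordered.
\end{lemma}
\begin{proof}
Label each tuple by the number of its trees that contain a vertex of $S$. Since $\pi$ is injective, labels never decrease along an arc.

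For a random tuple in layer $j$, let $Z$ count the roots in $S$ among its first $R$ trees. The distribution of $Z$ is binomial with parameters $R$ and $\delta$, for every $j$. The label differs from $Z$ only if one of the other roots lies in $S$, or some tree edge enters $S$ from outside. By (\ref{eq:eta}), this has probability at most
\[
(R_j-R)\delta+R_jD^N\eta\delta\le8KLN\gamma+4KD^N\eta\le\frac{\eps}{2N}.
\]
So the label distribution of each layer is within total variation distance $\eps/(2N)$ of that of $Z$. Let $w_a$ be the largest probability of label $a$ in any layer. Then $w_a\le\eps/2+\eps/(2N)\le\eps$ and $\sum_aw_a\le1+N\cdot\eps/(2N)$.
\end{proof}

\begin{lemma}\label{lem:collision}
In the \textsc{No} case, let $T\subseteq\mathcal T_j$ have measure at most $M\delta$. For a random tree in $\mathcal T_{j+1}$, the expected number of pairs of branches that both lie in $T$ is at most $\kappa:=10D^2M^2\eta^{1/3}\delta$.
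\end{lemma}
\begin{proof}
If $W\subseteq U$ has measure $m\delta$ with $m\ge1$, then a random subset of $W$ of measure $\delta$ contains any two given vertices of $W$ with probability at least $1/(2m^2)$. Hence $e(W)\le2m^2\eta\delta$. The same bound holds for every set of measure at most $m\delta$, as a set of measure below $\delta$ can be enlarged.

Let $h(v)$ be the probability that a random tree of $\mathcal T_j$ with root $v$ lies in $T$, and let $g=Ph$. Both functions take values in $[0,1]$ and have mean at most $M\delta$. Two given branches both lie in $T$ with probability $\E g^2=\E[g(u)h(v)]$, where $(u,v)$ is a random edge. Let $\nu=\eta^{1/3}$ and $W=\{g>\nu\}\cup\{h>\nu\}$, a set of measure at most $2M\delta/\nu$. Then
\[
\E[g(u)h(v)]\le\nu\,\E h+\nu\,\E g+e(W)\le2M\nu\delta+8M^2\nu\delta\le10M^2\nu\delta .
\]
There are fewer than $D^2$ pairs.
\end{proof}

\begin{lemma}\label{lem:sound}
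In the \textsc{No} case, the layered graph is mixing.
\end{lemma}
\begin{proof}
Let $A$ have measure at least $\eps$ in layer $j$. It suffices to show that a random tuple $Y$ in layer $j+1$ has an in-neighbor in $A$ with probability at least $1-\eps/2$. Closing $A$ under permutations of coordinates does not change its out-neighborhood, so assume that $A$ is symmetric.

Let $s=R_j-r$. Divide the trees of $Y$ into $s$ \emph{primary} trees, $Lr$ \emph{reserve} trees, and $L$ \emph{blocks} of $r$ trees, leaving $r$ trees unused. For now, imagine that the supply of independent reserve trees is unlimited. Let $F(x_1,\dots,x_i)$ be the probability that a uniformly random completion of $(x_1,\dots,x_i)$ lies in $A$.

We choose $x_1,\dots,x_s\in\mathcal T_j$ in turn. Write $Z_i=F(x_1,\dots,x_i)$, so that $Z_0\ge\eps$. In step $i$, define
\[
d(x)=F(x_1,\dots,x_{i-1},x)-Z_{i-1}.
\]
Inspect the $i$th primary tree and, independently with probability $\gamma$, also the next reserve tree. Let $x_i$ be a branch of an inspected tree that maximizes $d$.

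Let $\clip$ denote truncation to $[-\tau,\tau]$, and let $\xi(y)=\clip(\max_kd(y^k))$. The next two claims are conditional on the history before step $i$.

\begin{claim}\label{clm:drift}
$\E\xi\ge-\kappa$ and $\Pr[d(x_i)<-\tau]\le\kappa$.
\end{claim}
\begin{proof}
We have $\E d=0$ and $|d|\le1$. At least $r$ coordinates remain free. By symmetry, the projection of the indicator of $A$ onto the mean-zero functions of any one free coordinate is $d$. These projections are mutually orthogonal, so $r\,\E d^2\le1$. The set $T=\{|d|>\tau/2\}$ therefore has measure at most $4/(r\tau^2)\le M\delta$.

Let $J(y)$ count the pairs of branches of $y$ that lie in $T$. By Lemma~\ref{lem:collision}, $\E J\le\kappa$. If $d(x_i)<-\tau$, then the primary tree has $J\ge1$. This proves the second assertion.

Let $m(y)$ count the indices $k\ge2$ with $d(y^k)>\tau$. We claim that
\[
\xi(y)\ge\clip(d(y^1))+\frac\tau2\bigl(m(y)-J(y)\bigr).
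\]
This is clear if $m=0$. If $y^1\in T$, it follows from $J\ge\binom{m+1}2\ge m$. In the remaining case $\xi(y)=\tau$, $\clip(d(y^1))\le\tau/2$, and $m-J\le m-\binom m2\le1$.

Since $\clip(d)\ge d-\mathbf 1[d>\tau]$, taking expectations gives
\[
\E\xi\ge\Bigl(\frac{\tau(D-1)}2-1\Bigr)\Pr[d>\tau]-\kappa\ge-\kappa.\qedhere
\]
\end{proof}

\begin{claim}\label{clm:mgf}
The variable $\zeta_i=\clip(d(x_i))-\E\xi$ satisfies $\E e^{-\lambda\zeta_i}\le1$.
\end{claim}
\begin{proof}
Let $\xi'$ be an independent copy of $\xi$, and let $v$ be their variance. The variable $\clip(d(x_i))$ equals $\xi$ with probability $1-\gamma$ and $\max\{\xi,\xi'\}$ otherwise. Since $|\xi-\xi'|\le2\tau$,
\[
\E\zeta_i=\frac\gamma2\E|\xi-\xi'|\ge\frac{\gamma}{4\tau}\E(\xi-\xi')^2=2\lambda v,\qquad \E\zeta_i^2\le2v .
\]
Also $|\lambda\zeta_i|\le2\lambda\tau\le1$. Now apply $e^{-x}\le1-x+x^2$, which holds for $|x|\le1$.
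\end{proof}

By (\ref{eq:eta}), $s\kappa\le\eps/8$. Each of the following events has probability at most $\eps/8$.
\begin{enumerate}
\item Some step has $d(x_i)<-\tau$. This follows from Claim~\ref{clm:drift} and a union bound.
\item $\sum_i\zeta_i<-\eps/4$. By Claim~\ref{clm:mgf} and Markov's inequality, the probability is at most $e^{-\lambda\eps/4}$.
\item More than $Lr$ reserve trees are inspected. The expected number is $\gamma s\le2r$, so the probability is at most $2/L$.
\end{enumerate}
If none of them occurs, then $Z_s\ge Z_0+\sum_i(\zeta_i-\kappa)\ge\eps/2$. The first branches of the trees in a block then complete $(x_1,\dots,x_s)$ to a member of $A$ with probability at least $\eps/2$, independently for each block. All blocks fail with probability at most $(1-\eps/2)^L\le2/(\eps L)\le\eps/8$. The member of $A$ obtained in this way uses branches of distinct trees of $Y$, so it is an in-neighbor of $Y$.
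\end{proof}

Lemmas~\ref{lem:complete} and~\ref{lem:sound} prove Lemma~\ref{lem:layered}.

\section{Reduction from Arbitrary Lengths to Equal Lengths}\label{sec:unit}

Here $n$ is again the number of jobs, and $\delta=1/q$ as in Section~\ref{sec:alg}.

\begin{lemma}\label{lem:unit}
Given an instance with a uniform delay, in polynomial time one can either solve it exactly or construct a new instance with the following properties. All jobs have one length $p$, the delay is a positive integer multiple of $qp$, and the optimum is at most $(1+2\delta)\opt$. Any schedule of the new instance can be converted in polynomial time into a schedule of the original instance with no larger makespan.
\end{lemma}
\begin{proof}
Let $p_{\max}$ be the largest job length, so that $p_{\max}\le\opt\le np_{\max}$. If $c\ge np_{\max}$, then nothing arrives during an optimal schedule, and it is optimal to run each job with its ancestors on its own machine. So assume $c<np_{\max}$.

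\BfPara{Rounding}
Round $c$ and every $p_u$ up to a positive multiple of $g=\delta p_{\max}/n^2$. Schedules for the rounded values remain feasible for the original ones. Some optimal schedule has at most $n^2$ copies: keep one machine per job on which that job completes first, and keep only the first copy of each job on each machine. Sort these copies by start time and postpone the $k$th by $2(k-1)g$. A copy that waits for another is postponed by at least $2g$ more than that copy, which covers the growth of one length and one delay. So the optimum grows by at most $2n^2g\le2\delta\cdot\opt$.

\BfPara{Splitting}
Replace each job by a chain of pieces of length $p=g/q$. Incoming arcs enter the first piece and outgoing arcs leave the last. There are polynomially many pieces, and the optimum does not increase.

\BfPara{Converting back}
Take a schedule of the pieces, and let $s(v)$ be the earliest start of the first piece of $v$. In topological order, we give each $v$ a new machine that starts it, unsplit, at time $s(v)$. This suffices, because the last piece of $v$ cannot complete before $s(v)+p_v$.

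Let $i$ be a machine that starts the first piece of $v$ at time $s(v)$. Let $W$ be the set of ancestors $u$ of $v$ whose last piece is available on $i$ strictly before $s(u)+p_u+c$. The $k$th piece of $u$ cannot arrive before $s(u)+kp+c$. By downward induction on $k$, every piece of a job $u\in W$ first becomes available on $i$ by being run there. All these pieces are available at time $s(v)$, so $i$ has run them by then.

For $u\in W\cup\{v\}$, let $r(u)$ be the first time at which $i$ starts the first piece of $u$. The new machine runs these jobs in order of $r$, starting each $u$ as soon as the machine is free and time $r(u)$ has been reached. Consider an in-neighbor $u'$ of $u$. If $u'\in W$, it comes earlier in this order. Otherwise $r(u)\ge s(u')+p_{u'}+c$, so $u'$ has arrived by induction. The new machine is therefore feasible.

If $W$ is nonempty, the machine finishes it at time
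\[
\max_{u\in W}\Bigl(r(u)+\sum_{u'\in W:\ r(u')\ge r(u)}p_{u'}\Bigr).
\]
This is at most $s(v)$, because $i$ ran all the work in the sum during $[r(u),s(v)]$. Hence $v$ starts at time $r(v)=s(v)$.
\end{proof}

Rescaling time so that the delay equals 1 gives the normalization used in Section~\ref{sec:alg}.

\begin{thebibliography}{MDM18}\small

\bibitem[BK09]{BK09} N. Bansal and S. Khot. Optimal long code test with one free bit. FOCS, 2009.

\bibitem[BN15]{BN15} A. Bazzi and A. Norouzi-Fard. Towards tight lower bounds for scheduling problems. ESA, 2015. arXiv:1507.01906.

\bibitem[CC91]{CC91} J.-Y. Colin and P. Chr\'etienne. C.P.M. scheduling with small communication delays and task duplication. \emph{Operations Research} 39, 1991.

\bibitem[DKR20]{DKR20} S. Davies, J. Kulkarni, T. Rothvoss, J. Tarnawski, and Y. Zhang. Scheduling with communication delays via LP hierarchies and clustering. FOCS, 2020. arXiv:2004.09682.

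\bibitem[DKR22]{DKR22} S. Davies, J. Kulkarni, T. Rothvoss, S. Sandeep, J. Tarnawski, and Y. Zhang. On the hardness of scheduling with non-uniform communication delays. SODA, 2022. arXiv:2105.00111.

\bibitem[GRT26]{GRT26} V. Guruswami, X. Ren, and S. Tang. Inapproximability of unique-machine precedence scheduling for unit-length jobs. arXiv:2607.26590, 2026.

\bibitem[JKS93]{JKS93} H. Jung, L. Kirousis, and P. Spirakis. Lower bounds and efficient algorithms for multiprocessor scheduling of directed acyclic graphs with communication delays. \emph{Information and Computation} 105, 1993.

\bibitem[LR02]{LR02} R. Lep\`ere and C. Rapine. An asymptotic $O(\ln\rho/\ln\ln\rho)$-approximation algorithm for the scheduling problem with duplication on large communication delay graphs. STACS, 2002.

\bibitem[Man17]{Man17} P. Manurangsi. Inapproximability of maximum biclique problems, minimum $k$-cut and densest at-least-$k$-subgraph from the Small Set Expansion Hypothesis. arXiv:1705.03581, 2017.

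\bibitem[MDM18]{MDM18} S. Mahloujifar, D. Diochnos, and M. Mahmoody. Learning under $p$-tampering attacks. ALT, 2018. arXiv:1711.03707.

\bibitem[MM19]{MM19} S. Mahloujifar and M. Mahmoody. Can adversarially robust learning leverage computational hardness? ALT, 2019. arXiv:1810.01407.

\bibitem[MRS20]{MRS20} B. Maiti, R. Rajaraman, D. Stalfa, Z. Svitkina, and A. Vijayaraghavan. Scheduling precedence-constrained jobs on related machines with communication delay. FOCS, 2020. arXiv:2004.10776.

\bibitem[PLW96]{PLW96} M. Palis, J.-C. Liou, and D. Wei. Task clustering and scheduling for distributed memory parallel architectures. \emph{IEEE Transactions on Parallel and Distributed Systems} 7, 1996.

\bibitem[PY90]{PY90} C. Papadimitriou and M. Yannakakis. Towards an architecture-independent analysis of parallel algorithms. \emph{SIAM Journal on Computing} 19, 1990. Preliminary version in STOC, 1988.

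\bibitem[RS10]{RS10} P. Raghavendra and D. Steurer. Graph expansion and the Unique Games Conjecture. STOC, 2010.

\bibitem[RSY23]{RSY23} R. Rajaraman, D. Stalfa, and S. Yang. Scheduling under non-uniform job and machine delays. ICALP, 2023. arXiv:2207.13121.

\bibitem[Sve11]{Sve11} O. Svensson. Hardness of precedence constrained scheduling on identical machines. \emph{SIAM Journal on Computing} 40, 2011.

\end{thebibliography}
\end{document}
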